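\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\def\eps{\varepsilon}
\def\s{\sigma}
\def\Om{\Omega}
\def\es{\varnothing}
\def\sm{\setminus}
\def\sC{{\mathcal C}}
\def\FF{{\mathbb F}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dom}{dom}

\title{Resolution of dense random formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a random $k$-CNF formula with $n$ variables and $n^{k-1-\delta}$ clauses requires resolution refutations of size $\exp(n^{\Omega(1)})$. We also locate, to within a power of $\log n$, the number of clauses at which refutations of polynomial size appear. These facts follow from a lower bound for all locally sparse formulas that does not involve the number of variables. The same method shows that a system of short linear equations over $\FF_2$ with a refutation of size $S$ has one of width polynomial in $\log S$.
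\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about the number of random clauses needed before a formula has a short proof of unsatisfiability by resolution. A \emph{clause} $C$ is a disjunction of literals on distinct variables. We write $\var(C)$ for the set of these variables, and $\alpha_C$ for the assignment on $\var(C)$ that falsifies $C$. A \emph{formula} $F$ is a set of clauses. The resolution rule derives the clause $C\vee D$ from the \emph{premises} $C\vee x$ and $D\vee\neg x$, and $x$ is called the \emph{pivot}. A \emph{refutation} of $F$ is a derivation of the empty clause from $F$. Its \emph{size} is its number of clauses, and its \emph{width} is the greatest number of variables in any of them. The least size and least width of a refutation are denoted $S(F)$ and $w(F)$; both are infinite if $F$ is satisfiable.

Fix $k\ge3$. Let $F_{n,m}$ consist of $m$ clauses, drawn independently and uniformly from those on $k$ of $n$ given variables, and set
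\[
\rho=\left(n^{k-1}/m\right)^{1/(k-2)}.
\]
Beame, Karp, Pitassi and Saks \cite{BKPS} showed that, when $m/n$ exceeds a suitable constant, with high probability
\begin{equation}\label{eq:upper}
\log S(F_{n,m})=O(\rho+\log n).
\end{equation}
Thus there are refutations of polynomial size when $m\ge n^{k-1}/(\log n)^{k-2}$.

Lower bounds began with Chv\'atal and Szemer\'edi \cite{CS}, who treated $m=O(n)$. Bounds of the form $\exp(n^{\Omega(1)})$ were extended to $m\le n^{(k+2)/4-\delta}$ in \cite{BKPS,BW}. For $k=3$, the widest published range known to us is $m\le n^{3/2-\delta}$, due to Ben-Sasson \cite{BS}. The full range $m\le n^{k-1-\delta}$ was reached for tree-like refutations by Ben-Sasson and Galesi \cite{BG}. The standard tool for general refutations is the inequality
\begin{equation}\label{eq:BW}
\log S(F)=\Omega\bigl((w(F)-k)^2/n\bigr)
\end{equation}
of Ben-Sasson and Wigderson \cite{BW}. Since $w(F_{n,m})=O(\rho+\log n)$, this says nothing when $m\ge n^{k/2}$. The following theorem covers the remaining range, up to a power of $\log n$.

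\begin{thm}\label{thm:random}
There is an absolute constant $c>0$ such that, for $k\ge3$ and $m\ge n\ge\max\{k,8\}$, with probability at least $1-440/\rho$,
\[
\log S(F_{n,m})\ge c\,\rho^{1/16}(\log n)^{-3/8}.
\]
\end{thm}

In particular, with high probability $S(F_{n,m})\ge\exp(n^{\Omega(1)})$ when $m\le n^{k-1-\delta}$, and $S(F_{n,m})$ is superpolynomial when $m\le n^{k-1}/(\log n)^{23(k-2)}$.

Only one property of $F_{n,m}$ is used. For a set $A$ of variables, let $\kappa(A)$ be the number of clauses $C\in F$ with $\var(C)\subseteq A$. We call $F$ \emph{$(r,\eps)$-sparse} if $\kappa(A)\le(1-\eps)|A|$ whenever $|A|\le r$.

\begin{thm}\label{thm:sparse}
There is an absolute constant $c>0$ such that every $(r,\eps)$-sparse formula $F$, with $0<\eps\le1$, satisfies $\log S(F)\ge c(\eps^6r)^{1/16}$.
\end{thm}

The number of variables cannot be removed from \eqref{eq:BW} in general, by an example of Bonet and Galesi \cite{BoG}. It can be removed for linear systems, at the price of a worse exponent. A \emph{$k$-parity formula} is obtained from a system of linear equations over $\FF_2$, each in at most $k$ variables, by replacing each equation with the clauses that forbid its non-solutions.

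\begin{thm}\label{thm:parity}
There is an absolute constant $c'$ such that every unsatisfiable $k$-parity formula $F$ satisfies $w(F)\le k+c'(\log S(F))^{25}$.
\end{thm}

It follows that a search through the clauses of small width refutes a $k$-parity formula on $n$ variables in time $n^{O(k+(\log S(F))^{25})}$. For general formulas, finding a refutation of near-minimal size is NP-hard \cite{AM}.

Section \ref{sec:ext} contains two ways of extending a partial assignment at random. In Section \ref{sec:walk} we describe a schedule for resampling an assignment while walking through a refutation. Theorems \ref{thm:sparse} and \ref{thm:parity} are proved in Sections \ref{sec:sparse} and \ref{sec:parity}.

\begin{remark}
We have not optimized the exponents $1/16$ and $25$. It is natural to expect that both may be replaced by $1$, but our method does not give this.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:random}, assuming Theorem \ref{thm:sparse}]
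Let $\eps=1/\log n\le\frac12$ and $r=\rho/220$, and note that $\rho\le n$. For $1\le a\le r$, let $q$ be the least integer exceeding $(1-\eps)a$. The probability that some set $A$ of size $a$ has $\kappa(A)\ge q$ is at most
\[
\binom na\binom mq\Bigl(\frac an\Bigr)^{kq}
\le\Bigl(\frac{en}a\Bigr)^a\Bigl\{2e\,\frac an\Bigl(\frac a\rho\Bigr)^{k-2}\Bigr\}^q
\le\Bigl(\frac{en}a\Bigr)^az^q,
\qquad z=\frac{2ea^2}{n\rho}.
\]
Since $n^{-2}\le z\le1$, we have $z^q\le z^{(1-\eps)a}\le(e^2z)^a$. The above probability is therefore at most $(110a/\rho)^a\le(110a/\rho)2^{1-a}$. On summing over $a$, we find that $F_{n,m}$ is $(r,\eps)$-sparse with probability at least $1-440/\rho$.
\end{proof}

\section{Random extensions of partial assignments}\label{sec:ext}

An assignment on a set $A$ of variables is called \emph{valid} if it satisfies every $C\in F$ with $\var(C)\subseteq A$.

\subsection{Sparse formulas}

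Let $F$ be $(r,\eps)$-sparse and $\theta\in[0,1]$. A set $P$ with $|P|\le r$ is \emph{$\theta$-closed} if
\[
\kappa(B)-\kappa(P)\le\theta|B\sm P|\qquad\text{whenever }P\subseteq B,\ |B|\le r.
\]
The condition weakens as $\theta$ increases, and $\es$ is $(1-\eps)$-closed. For $|A|\le r$, consider the sets $B\supseteq A$ with $|B|\le r$ that maximize $h(B)=\kappa(B)-\theta|B|$. Let $\cl_\theta(A)$ be one of least cardinality, with ties broken by a fixed rule. Closure operations of this type are standard in proof complexity; see \cite{AR}.

\begin{prop}\label{prop:cl}
The set $\cl_\theta(A)$ is $\theta$-closed, and the following hold.
\begin{itemize}
\item[\rm(a)] If $P$ is $(\theta-\eta)$-closed, $\eta>0$, and $|P\cup A|\le r$, then $|\cl_\theta(P\cup A)\sm P|\le|A|/\eta$.
\item[\rm(b)] If $M\supseteq A$ is $\theta$-closed and $|M\cup\cl_\theta(A)|\le r$, then $\cl_\theta(A)\subseteq M$.
\end{itemize}
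\end{prop}

\begin{proof}
The first claim holds by maximality. For (a), let $B=\cl_\theta(P\cup A)$. Then $h(B)\ge h(P\cup A)\ge h(P)-|A|$, whence
\[
\theta|B\sm P|-|A|\le\kappa(B)-\kappa(P)\le(\theta-\eta)|B\sm P|.
\]
For (b), let $B=\cl_\theta(A)$. Since $h$ is supermodular and $h(B\cup M)\le h(M)$, we have $h(B\cap M)\ge h(B)$. By the minimality of $|B|$, it follows that $B\cap M=B$.
\end{proof}

\begin{prop}\label{prop:ext}
Let $K$ be $\theta$-closed, $K\subseteq M$, $|M|\le r$, and $D=M\sm K$. Let $\Gamma$ be a set of assignments, each defined on a subset of $D$, such that
\[
\sum_{\gamma\in\Gamma}\Bigl(\frac{1+\theta}2\Bigr)^{|\dom\gamma|}<1.
\]
Every valid assignment on $K$ has a valid extension to $M$ that extends no member of $\Gamma$.
\end{prop}

The proof reserves one variable for each new clause, and tosses fair coins for the others. The reserved set is found by pipage rounding, as in \cite{AS,CCPV}.

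\begin{proof}
Let $\mathcal N$ be the set of clauses counted by $\kappa(M)$ but not by $\kappa(K)$. If $\mathcal X\subseteq\mathcal N$, and $D'$ is the set of variables of $D$ that occur in $\mathcal X$, then
\[
|\mathcal X|\le\kappa(K\cup D')-\kappa(K)\le\theta|D'|.
\]
By the max-flow min-cut theorem, each clause of $\mathcal N$ can divide a unit mass among its variables in $D$ in such a way that every $x\in D$ receives a total $y_x\le\theta$. Since the bipartite matching polytope is integral, the vector $y$ lies in the convex hull $Q$ of the indicators $1_Y$ of those sets $Y\subseteq D$ that can be perfectly matched to $\mathcal N$. These sets are the bases of a transversal matroid, so every edge of $Q$ is parallel to a difference of two coordinate vectors (see \cite[Chap.~40]{Sch}).

Let
\[
\Phi(z)=\sum_{\gamma\in\Gamma}\ \prod_{x\in\dom\gamma}\frac{1+z_x}2,\qquad z\in Q,
\]
so that $\Phi(y)<1$. This polynomial is multilinear with non-negative coefficients, and hence is concave on each segment in $Q$ parallel to an edge. From a relatively interior point of a face of positive dimension, we may therefore move to the boundary of that face without increasing $\Phi$. By iteration, some vertex $1_Y$ has $\Phi(1_Y)<1$.

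Set each variable of $Y$ so as to satisfy the clause matched to it, and give the variables of $D\sm Y$ independent uniform values. The resulting assignment on $M$ is valid. It extends $\gamma$ with probability at most $2^{-|\dom\gamma\sm Y|}$, and the sum of these bounds is $\Phi(1_Y)$.
\end{proof}

\subsection{Parity formulas}\label{ssec:lin}

Let $F$ be a $k$-parity formula, and let $r\ge k$ be an integer with $w(F)>r$. By a theorem of Atserias and Dalmau \cite{AD}, there is a non-empty family of valid assignments, closed under restriction, in which every member with at most $r$ variables has an extension to any further variable. For $|A|\le r$, let $\Om_A\subseteq\FF_2^A$ be the affine hull of the members with domain $A$. The elements of $\Om_A$ are valid because the constraints are linear. Moreover, restriction maps $\Om_B$ onto $\Om_A$ when $A\subseteq B$.

Let $V(A)$ be the space of affine functions from $\Om_A$ to $\FF_2$, modulo constants. For $A\subseteq B$, the natural map $V(A)\to V(B)$ is injective, and we treat it as an inclusion. Sums and intersections of such spaces, and of their subspaces, are taken inside $V(B)$, where $B$ is any set of size at most $r$ containing all the variables concerned. By injectivity, the choice of $B$ is immaterial. Note that $V(A\cup A')=V(A)+V(A')$. Assignments on $A$ and $A'$ are called \emph{compatible} if they have a common extension in $\Om_{A\cup A'}$.

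We use next the fact that a surjective affine map preserves uniform measure, as is done for the even subgraphs of a graph in \cite[Sect.~2]{GJ}.

\begin{prop}\label{prop:unif}
Let $K\subseteq M$ and $|M\cup X|\le r$. Let $\s$ be chosen uniformly from the extensions in $\Om_M$ of a given element of $\Om_K$. A given assignment on $X$ is compatible with $\s$ with probability at most $2^{-d}$, where
\[
d=\dim\bigl(V(X)\cap V(M)\bigr)-\dim\bigl(V(X)\cap V(K)\bigr).
\]
\end{prop}

\begin{proof}
Choose affine functions $f_1,\dots,f_d$ on $\Om_{M\cup X}$ whose classes lie in $V(X)\cap V(M)$ and are independent modulo $V(K)$. Each is determined by the coordinates in $M$, and also by those in $X$. Compatibility therefore prescribes the vector $(f_j(\s):1\le j\le d)$. An affine function that is constant on one fibre of $\Om_M\to\Om_K$ is constant on every fibre, and so its class lies in $V(K)$. Thus no non-trivial combination of the $f_j(\s)$ is constant, and the vector is uniform on $\FF_2^d$.
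\end{proof}

\section{Walking through a refutation}\label{sec:walk}

Let $F$ be unsatisfiable and without the empty clause. Fix a refutation of size $S=S(F)$, and let $L\ge2$ be the least integer with $2^L>S$. As in the game of Pudl\'ak \cite{Pud}, we shall construct a walk $C_0,C_1,\dots$, in which $C_0$ is the empty clause and $C_t$ is a premise of $C_{t-1}$. The pivot used to derive $C_t$ is denoted $x_t$, so that
\begin{equation}\label{eq:step}
\var(C_t)\subseteq\var(C_{t-1})\cup\{x_{t-1}\}.
\end{equation}
The clauses of a walk are distinct, and hence all times are less than $2^L$.

For $t\ge1$, let $2^j$ be the greatest power of $2$ dividing $t$, and write $t^\pm=t\pm2^j$. The \emph{stack} of $t$ is defined by $\beta(0)=\{0\}$ and $\beta(t)=\{t\}\cup\beta(t^-)$. Its members are obtained by deleting the lowest ones from the binary expansion of $t$. Thus $|\beta(t)|\le L+1$, and
\begin{equation}\label{eq:stack}
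s\in\beta(t)\quad\text{if and only if}\quad s\le t<s^+,\qquad s\ge1.
\end{equation}
For $s\ge1$, we write $s_0=s$ and $s_{j+1}=s_j^+$.

\begin{prop}\label{prop:binary}
Let $1\le s\le t<2^L$.
\begin{itemize}
\item[\rm(a)] We have $\beta(t^-)\subseteq\beta(t-1)$, and $p^+=t$ for every $p\in\beta(t-1)\sm\beta(t^-)$.
\item[\rm(b)] For all $j\ge0$, we have $s_j^-\in\beta(s^-)$. If $\ell$ is greatest with $s_\ell\le t$, then $\ell<L$ and $s_\ell\in\beta(t)$.
\item[\rm(c)] At most $L$ integers $p\in[1,2^L)$ satisfy $p^-<s\le p^+$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is read from the expansion $t-1=t^-+2^{j-1}+\dots+2+1$. For (b), observe that $(s^+)^-$ is obtained from $s$ by deleting its lowest block of consecutive ones, and that $s^+$ is divisible by a higher power of $2$ than is $s$. The last claim of (b) follows from \eqref{eq:stack}. For (c), the intervals $(p^-,p^+]$ of any given length are disjoint, and there are $L$ possible lengths.
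\end{proof}

The walk will be guided by assignments $\s_t$. At time $t$ we retain $\s_{t^-}$ and the values needed to falsify $C_t$, and we choose all other values afresh. By (c), a variable that is assigned throughout a period starting at $s$ can be resampled at only $L$ times in that period, and each resampling is of little help in falsifying any one wide clause. We keep assigned the variables that are frequent in certain families of wide clauses. A wide clause reached by the walk must then contain many infrequent variables, each of which places it in a family half as large as before. After $L$ halvings no clause is left.

The assignment of frequent variables goes back to \cite{CEI,BW}, and the schedule $t\mapsto t^-$ is that of the logarithmic method of Bentley and Saxe \cite{BSx}. Other ways around the dependence on $n$ in \eqref{eq:BW}, for particular classes of formulas, are the pseudo-width of Razborov \cite{Raz} and the heavy width of Sokolov \cite{Sok}.

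\section{Refutations of sparse formulas}\label{sec:sparse}

We prove Theorem \ref{thm:sparse} in this section. Let $F$ be unsatisfiable and $(r,\eps)$-sparse; it does not contain the empty clause, since $\kappa(\es)=0$. Set
\[
b=\lceil4L^2/\eps\rceil,\qquad W=2L^2b,\qquad N=\lceil5LW/\eps\rceil,
\]
\[
H=\frac{4(L+1)}\eps\Bigl(1+\frac{4W}\eps(1+2LWN)\Bigr)=O(L^{15}\eps^{-6}).
\]
It suffices to derive a contradiction from the assumption $r\ge(L+2)H$. Let
\[
\theta=1-\frac\eps2,\qquad\theta_j=1-\eps+\frac{j\eps}{4(L+1)},\quad0\le j\le L+1,
\]
so that $\theta_j\le\theta-\eps/4$. A \emph{target} is a clause of the refutation with exactly $W$ variables.

\subsection{The construction}

We shall define sets $K_t\subseteq M_t$ and assignments $\s_t$ on $M_t$ such that:
\begin{itemize}
\item[(i)] $M_t$ is $\theta_{|\beta(t)|}$-closed, $|M_t|\le|\beta(t)|H$, and $x_t\in M_t$;
\item[(ii)] $\var(C_t)\subseteq K_t$, and $\s_t$ is valid and falsifies $C_t$;
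\item[(iii)] for $t\ge1$, we have $M_{t^-}\subseteq K_t\subseteq M_{t-1}$, and $\s_t$ agrees with $\s_{t-1}$ on $K_t$.
\end{itemize}
By (iii), Proposition \ref{prop:binary}(a), and induction, $\s_t$ extends $\s_s$ for every $s\in\beta(t)$. We take $K_0=I_0=\es$, and write
\[
I_t=K_t\sm M_{t^-},\qquad D_t=M_t\sm K_t,\qquad J_t=\bigcup_{s\in\beta(t)}I_s.
\]
Thus $M_t$ is the disjoint union of the sets $I_s$ and $D_s$ over $s\in\beta(t)$.

Each $y\in J_t$, and also a permanent dummy symbol $*$, carries families $\sC_0(y),\dots,\sC_L(y)$ of targets with
\begin{equation}\label{eq:size}
|\sC_i(y)|\le2^{-i}S.
\end{equation}
Let $U(y)$ be the set of variables that, for some $i<L$, occur in more than $2^{-i-1}S/N$ members of $\sC_i(y)$. By \eqref{eq:size}, $|U(y)|\le2LWN$. The family $\sC_0(*)$ contains all targets, and the other $\sC_i(*)$ are empty.

At time $0$, put $M_0=\cl_{\theta_1}(\{x_0\}\cup U(*))$, which satisfies (i) by Proposition \ref{prop:cl}(a), and choose $\s_0$ as in Step 4 below. For $t\ge1$, so long as $C_{t-1}$ is not a target, proceed as follows. The assumption $r\ge(L+2)H$ guarantees the size conditions of Propositions \ref{prop:cl} and \ref{prop:ext} throughout.

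\smallskip\noindent\emph{Step 1.}
Let $C_t$ be the premise of $C_{t-1}$ falsified by $\s_{t-1}$. It has at most $W$ variables by \eqref{eq:step}. It is not in $F$, since $\s_{t-1}$ is valid, and so $x_t$ is defined. Put
\begin{equation}\label{eq:K}
K_t=\cl_\theta\bigl(M_{t^-}\cup\var(C_t)\bigr).
\end{equation}
By Proposition \ref{prop:cl}, $|I_t|\le4W/\eps$ and $K_t\subseteq M_{t-1}$. In particular, $|J_t|<N$.

\smallskip\noindent\emph{Step 2.}
The variables of $J_t\cap J_{t-1}$ keep their families. Those of $J_t\sm J_{t-1}\subseteq I_t$ are said to \emph{enter} at time $t$. They do so one by one, and receive new families. When $x$ enters, put $\sC_0(x)=\es$ and
\begin{equation}\label{eq:family}
\sC_{i+1}(x)=\bigcup_{y:\,x\notin U(y)}\{E\in\sC_i(y):x\in\var(E)\},\qquad i<L,
\end{equation}
where $y$ ranges over $*$ and the members of $J_t$ that already have their families. There are at most $N$ terms, each of size at most $2^{-i-1}S/N$, and so \eqref{eq:size} holds for $x$.

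\smallskip\noindent\emph{Step 3.}
Put
\[
M_t=\cl_{\theta_{|\beta(t)|}}\Bigl(K_t\cup\{x_t\}\cup\bigcup_{y\in I_t}U(y)\Bigr).
\]
Proposition \ref{prop:cl}(a) with $P=M_{t^-}$ gives $|M_t\sm M_{t^-}|\le H$, and (i) follows.

\smallskip\noindent\emph{Step 4.}
Let $0\le\ell<L$ (with $\ell=0$ if $t=0$), and let $B_1,\dots,B_\ell,E$ be clauses of the refutation with at most $W$ variables each. Consider the set
\begin{equation}\label{eq:test}
D_t\cap\var(E)\cap\bigcap_{j=1}^\ell\cl_\theta\bigl(M_{t_j^-}\cup\var(B_j)\bigr).
\end{equation}
Although the times $t_j$ lie in the future, the sets $M_{t_j^-}$ have already been constructed, by Proposition \ref{prop:binary}(b). Whenever \eqref{eq:test} has at least $b$ elements, place the restriction of $\alpha_E$ to it in a list $\Gamma_t$. Then $|\Gamma_t|\le(S+1)^L\le2^{L^2}$, while $(1-\eps/4)^b\le e^{-L^2}$. By Proposition \ref{prop:ext}, the restriction of $\s_{t-1}$ to $K_t$ (the empty assignment, if $t=0$) has a valid extension $\s_t$ to $M_t$ that extends no member of $\Gamma_t$. This gives (ii) and (iii).

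\subsection{The walk reaches no target}

The walk cannot continue for ever, so it arrives at some time $T$ at a target $E=C_T$. We show that this is impossible.

For $0\le p\le T$, let $p_1,\dots,p_\ell$ be the terms of $p^+,p^{++},\dots$ that do not exceed $T$ (there are none if $p=0$), and put
\[
Z_p=D_p\cap\var(E)\cap K_{p_1}\cap\dots\cap K_{p_\ell}.
\]
For $j<\ell$, the assignment $\s_{p_{j+1}-1}$ extends $\s_{p_j}$ by \eqref{eq:stack}, and agrees with $\s_{p_{j+1}}$ on $K_{p_{j+1}}$. Furthermore, $\s_T$ extends $\s_{p_\ell}$ and falsifies $E$. Hence $\s_p$ agrees with $\alpha_E$ on $Z_p$. By \eqref{eq:K}, $Z_p$ is one of the sets \eqref{eq:test} considered at time $p$, and therefore
\begin{equation}\label{eq:Z}
|Z_p|<b,\qquad0\le p\le T.
\end{equation}

Let $X=\var(E)\cap J_T$. Every other variable of $E$ lies in $D_p\cap\var(E)=Z_p$ for some $p\in\beta(T)$. Thus
\begin{equation}\label{eq:X}
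|X|\ge W-(L+1)b\ge L^2b.
\end{equation}
Order the variables of $X$ according to their last entries. From now on, $\sC_i(y)$ and $U(y)$ refer to the last entry of $y$.

\begin{prop}\label{prop:few}
For $y\in X$, fewer than $Lb$ of the variables following $y$ in $X$ belong to $U(y)$.
\end{prop}

\begin{proof}
Let $y$ last enter at time $s$. For $s\le t\le T$, we have $y\in I_q$ for some $q\in\beta(t)$. If $q<s$, then $q\in\beta(s-1)$ by \eqref{eq:stack}, which is impossible since $y\notin J_{s-1}$. Therefore $q\ge s$, and Step 3 at time $q$ gives
\begin{equation}\label{eq:held}
U(y)\subseteq M_t,\qquad s\le t\le T.
\end{equation}

Let $x\in X\cap U(y)$ last enter at time $u\ge s$. Then $x\in I_u\subseteq M_{u-1}\sm M_{u^-}$ and $x\notin J_{u-1}$. Hence $x\in D_p$ for some $p\in\beta(u-1)\sm\beta(u^-)$, and $p^+=u$ by Proposition \ref{prop:binary}(a). Since $x\notin M_{p^-}$, it follows from \eqref{eq:held} that $p^-<s\le p^+$.

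Suppose that $j\ge1$ and $p_j\le T$. Then $x\in J_{p_j}$, because $p_j\ge u$. Also $x\notin M_{p_j^-}$, because $M_{p_j^-}\subseteq M_{p^-}$. Thus $x\in I_{p_j}\subseteq K_{p_j}$, and we conclude that $x\in Z_p$. By Proposition \ref{prop:binary}(c) there are at most $L$ possible values of $p$, and \eqref{eq:Z} completes the proof.
\end{proof}

Let $y_1$ be the first variable of $X$, and let $y_{i+1}$ be the first variable after $y_i$ that is not in $U(y_i)$. By \eqref{eq:X} and Proposition \ref{prop:few}, this defines $y_1,\dots,y_L$. Now $U(*)\subseteq M_0$, which is disjoint from $J_T$. So $y_1\notin U(*)$, and $E\in\sC_1(y_1)$ by \eqref{eq:family}. When $y_{i+1}$ last enters, $y_i$ is among the variables $y$ in \eqref{eq:family}. By induction, $E\in\sC_i(y_i)$ for all $i\le L$. But $|\sC_L(y_L)|\le2^{-L}S<1$. This contradiction proves Theorem \ref{thm:sparse}.

\section{Refutations of parity formulas}\label{sec:parity}

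We turn to Theorem \ref{thm:parity}. The plan is the same, with subspaces in place of sets of variables. We may assume that $F$ does not contain the empty clause. Set
\[
b=L(L+1),\qquad g=(L+1)b,\qquad W=L(Lg+1),\qquad N=LW+1.
\]
Suppose that $w(F)>r=k+c_0L^{25}$, where $c_0$ is a large absolute integer constant, and adopt the notation of Section \ref{ssec:lin}. Each relation below concerns a union of $O(L)$ sets of $O(L^{24})$ variables, together with at most $k$ further variables. It therefore makes sense if $c_0$ is large enough.

For each clause $C$ of the refutation, fix a set $A_C\subseteq\var(C)$ that is maximal subject to $\dim V(A_C)=|A_C|\le W$. We now call $C$ a \emph{target} if $|A_C|=W$. If $C$ is not a target, then
\begin{equation}\label{eq:span}
V(\{x\})\subseteq V(A_C),\qquad x\in\var(C).
\end{equation}
A \emph{pattern} is an assignment that is the union of at most $L+1$ of the restrictions $\alpha_C|_{A_C}$. There are at most $S^{L+1}<2^b$ patterns. We say that $\s\in\Om_M$ \emph{rejects} $C$ if, for each $x\in\var(C)$, every extension of $\s$ in $\Om_{M\cup\{x\}}$ gives $x$ the value $\alpha_C(x)$. No clause $C$ of $F$ is rejected, since $\s$ has a valid extension to $M\cup\var(C)$.

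\subsection{The construction}

As before, the walk stops at its first target. Write
\[
A_t=A_{C_t},\qquad J_t=\bigcup_{s\in\beta(t)}A_s,\qquad V_t=V(J_t),
\]
so that $A_0=\es$ and $|J_t|\le LW$. By \eqref{eq:step}, \eqref{eq:span}, and Proposition \ref{prop:binary}(a), we have $V_t\subseteq V_{t-1}+V(\{x_{t-1}\})$. Define $G(t,t)=V_t$, and $G(s,t)=G(s,t-1)\cap V_t$ for $s<t$. Then
\[
0=G(0,t)\subseteq G(1,t)\subseteq\dots\subseteq G(t,t)=V_t,
\]
and each inclusion has codimension at most $1$. We call $s\le t$ \emph{live at $t$} if $s=0$ or $G(s-1,t)\ne G(s,t)$. At most $N$ times are live at $t$, and if $s$ is live at $t$ then it is live throughout $[s,t]$. Since $V_{s_j}\subseteq V_u$ for $s_j\le u<s_{j+1}$,
\begin{equation}\label{eq:G}
G(s,t)=V_{s_0}\cap\dots\cap V_{s_\ell},\qquad1\le s\le t,
\end{equation}
where $\ell$ is greatest with $s_\ell\le t$.

To each time $t$ we attach families $\sC_0(t),\dots,\sC_L(t)$ of targets, with $|\sC_i(t)|\le2^{-i}S$. We attach also a set $U_t$ of at most $2LWN^2$ variables such that, for all $i<L$ and all sets $J$ with $|J|\le N$,
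\begin{equation}\label{eq:U}
\bigl|\{E\in\sC_i(t):V(A_E)\cap V(J)\not\subseteq V(U_t)\}\bigr|\le2^{-i-1}S/N.
\end{equation}
Given the families, we find $U_t$ by starting from $\es$ and adding $J$ whenever \eqref{eq:U} fails for a pair $i,J$. Each such addition raises $\sum_{E\in\sC_i(t)}\dim(V(A_E)\cap V(U_t))$ by more than $2^{-i-1}S/N$. This sum never decreases and is at most $2^{-i}SW$, so each $i$ causes at most $2WN$ additions.

The family $\sC_0(0)$ contains all targets, and the other $\sC_i(0)$ are empty. For $t\ge1$, put $\sC_0(t)=\es$ and
\begin{equation}\label{eq:family2}
\sC_{i+1}(t)=\bigcup_{s<t,\ s\text{ live at }t}\{E\in\sC_i(s):V(A_E)\cap V_t\not\subseteq V(U_s)\}.
\end{equation}
The required bound on its size follows from \eqref{eq:U}.

Let $K_0=\es$, let $K_t=M_{t^-}\cup A_t$ for $t\ge1$, and put
\[
M_t=K_t\cup\{x_t\}\cup\bigcup_{s\text{ live at }t}U_s.
\]
The sets $M_0$ and $M_t\sm M_{t^-}$ have size $O(LWN^3)=O(L^{24})$.

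It remains to define the walk, and the assignments $\s_t\in\Om_{M_t}$ that guide it. Suppose that $C_{t-1}$ is not a target and is rejected by $\s_{t-1}$. Then $\s_{t-1}$ rejects one of its premises, which we take as $C_t$; in particular, $C_t\notin F$. Extend $\s_{t-1}$ to an element $\s_t'$ of $\Om_{M_{t-1}\cup A_t}$, and note that $\s_t'$ agrees with $\alpha_{C_t}$ on $A_t$. By Proposition \ref{prop:unif} and a union bound, there exists $\s_t\in\Om_{M_t}$, agreeing with $\s_t'$ on $K_t$, such that
\begin{equation}\label{eq:coins}
\dim\bigl(V(X)\cap V(M_t)\bigr)-\dim\bigl(V(X)\cap V(K_t)\bigr)<b
\end{equation}
whenever $X$ is the domain of a pattern compatible with $\s_t$. We choose $\s_0$ subject to the same condition. As before, $\s_t$ extends $\s_s$ for $s\in\beta(t)$. If $C_t$ is not a target, the values on $A_t$ determine each variable of $C_t$, by \eqref{eq:span}. Hence $\s_t$ rejects $C_t$, and the construction continues.

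\subsection{The walk reaches no target}

Let $E=C_T$ be the target at which the walk stops.

\begin{prop}\label{prop:codim}
Let $u\le T$, and suppose that either $t\in\beta(u)$ or $u=t^+$. Every subspace $Z$ of $V(J_t\cup A_u)\cap V(M_t)$ satisfies $\dim(Z\cap V_t)\ge\dim Z-g$.
\end{prop}

\begin{proof}
Let $X=J_t\cup A_u$. The assignment $\s_u$ in the first case, or $\s_u'$ in the second, extends $\s_t$, and its restriction to $X$ is a pattern. This pattern is compatible with $\s_s$ for every $s\in\beta(t)$. For such $s$, write $Q_s=V(X)\cap V(M_s)\supseteq V_s$. If $s\ge1$, then $A_s\subseteq X$ and the modular law give
\[
V(X)\cap V(K_s)=Q_{s^-}+V(A_s),\qquad\text{while}\qquad V_s=V_{s^-}+V(A_s).
\]
By \eqref{eq:coins}, $\dim(Q_s/V_s)\le\dim(Q_{s^-}/V_{s^-})+b$, and also $\dim Q_0\le b$. Therefore $\dim(Q_t/V_t)\le(L+1)b=g$. This suffices, since $Z\subseteq Q_t$.
\end{proof}

Let $f(s)=\dim(V(A_E)\cap G(s,T))$. This function rises from $f(0)=0$ to $f(T)=W$ in unit steps, which occur only at times live at $T$. We claim that
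\begin{equation}\label{eq:key}
\dim\bigl(V(A_E)\cap V(U_s)\bigr)\le f(s)+Lg\qquad\text{if $s$ is live at $T$}.
\end{equation}
Write $Z=V(A_E)\cap V(U_s)$. For $s=0$, apply Proposition \ref{prop:codim} with $(t,u)=(0,T)$. For $s\ge1$, let $\ell<L$ be greatest with $s_\ell\le T$. Since $s$ is live at each of $s_0,\dots,s_\ell$, we have $Z\subseteq V(M_{s_j})$ for $j\le\ell$. By the proposition with $(t,u)=(s_\ell,T)$, intersecting $Z$ with $V_{s_\ell}$ lowers its dimension by at most $g$. By Proposition \ref{prop:binary}(b), $V_{s_j}\subseteq V(J_{s_{j-1}}\cup A_{s_j})$. We may therefore continue with $(t,u)=(s_{j-1},s_j)$ for $j=\ell,\dots,1$, losing at most $g$ on each intersection with $V_{s_{j-1}}$. By \eqref{eq:G}, the space that remains is $Z\cap G(s,T)$, and \eqref{eq:key} follows.

For $0\le i\le L$, let $\tau_i$ be the least $s$ with $f(s)=i(Lg+1)$. These times are live at $T$, and $\tau_0=0$. For $i<L$, by \eqref{eq:key},
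\[
\dim\bigl(V(A_E)\cap V_{\tau_{i+1}}\bigr)\ge f(\tau_{i+1})>\dim\bigl(V(A_E)\cap V(U_{\tau_i})\bigr),
\]
so that $V(A_E)\cap V_{\tau_{i+1}}\not\subseteq V(U_{\tau_i})$. Since $\tau_i$ is live at $\tau_{i+1}$, it follows from \eqref{eq:family2} by induction that $E\in\sC_i(\tau_i)$ for all $i\le L$. But $\sC_L(\tau_L)$ is empty. Hence $w(F)\le k+c_0L^{25}$, and Theorem \ref{thm:parity} is proved.

\begin{thebibliography}{99}

\bibitem{AS} A. A. Ageev and M. I. Sviridenko, Pipage rounding: a new method of constructing algorithms with proven performance guarantee, \emph{J. Comb. Optim.} 8 (2004), 307--328.

\bibitem{AR} M. Alekhnovich and A. A. Razborov, Lower bounds for polynomial calculus: non-binomial case, \em
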